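\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb,mathrsfs}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bG}{\mathbf G}
\newcommand{\bB}{\mathbf B}
\newcommand{\bP}{\mathbf P}
\newcommand{\bT}{\mathbf T}
\newcommand{\co}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\sC}{\mathscr C}
\newcommand{\sF}{\mathscr F}
\newcommand{\sK}{\mathscr K}
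\newcommand{\sW}{\mathscr W}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fz}{\mathfrak z}
\newcommand{\HH}{\mathsf H}
\newcommand{\hS}{\widehat S(U^p,E)}
\newcommand{\an}{\mathrm{an}}
\newcommand{\IC}{\mathrm{IC}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\len}{length}

\begin{document}

\title{Multiplicities on Bernstein eigenvarieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\rho$ be an automorphic Galois representation for a definite unitary group which is generic potentially crystalline at $p$, but not necessarily trianguline. Under the Taylor--Wiles hypothesis we compute the exact multiplicity of every companion constituent in the locally analytic socle of the $\rho$-eigenspace of $p$-adic automorphic forms. It is the classical multiplicity times the number of local generators of the Hodge filtration on the intersection cohomology $D$-module of a Schubert variety. We also compute the spaces of eigenforms at all companion points on Bernstein eigenvarieties. The parabolic subgroup is arbitrary. The proof identifies the sheaves on patched Bernstein eigenvarieties as square roots of twisted canonical sheaves.
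\end{abstract}

\tableofcontents

\section{Introduction}

Fix a prime $p$. Breuil's locally analytic socle conjecture \cite[Conj.~5.3]{Br} predicts which of certain irreducible locally analytic representations, the companion constituents, embed in a Hecke eigenspace of $p$-adic automorphic forms. Breuil and Ding \cite{BD} introduced Bernstein eigenvarieties in order to study this question for non-trianguline Galois representations. In this paper we determine \emph{how many times} each companion constituent embeds.

We first describe the global setting. Let $F/F^+$ be a CM extension in which all places above $p$ split. Let $G/F^+$ be a unitary group, compact at infinity, with $G_F\cong\GL_n$. Choosing a place $\widetilde v$ of $F$ above each $v|p$, we have $G_p:=G(F^+\otimes\Q_p)=\prod_{v|p}\GL_n(F_{\widetilde v})$. For a tame level $U^p=\prod U_v$ and a large finite extension $E$ of $\Q_p$, let $\hS$ be the Banach representation of $G_p$ on the continuous functions $G(F^+)\backslash G(\mathbb A_{F^+}^\infty)/U^p\to E$. Let $\rho:\Gal_F\to\GL_n(E)$ be a continuous representation, and $\fm_\rho$ the associated ideal of Hecke operators. We work under the Taylor--Wiles hypothesis of \cite{BD}.

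\begin{hypothesis}\label{TW}
(1) The prime $p$ is odd and $\zeta_p\notin F$.

(2) At all finite places, $F/F^+$ is unramified and $G$ is quasi-split.

(3) The group $U_v$ is hyperspecial for every inert $v$.

(4) The reduction $\overline\rho$ is absolutely irreducible, with adequate image on $\Gal_{F(\zeta_p)}$.
\end{hypothesis}

Suppose that each $\rho_{\widetilde v}$ is potentially crystalline with distinct Hodge--Tate weights, and let $\lambda$ be the corresponding dominant weight. Suppose also that $\rho_{\widetilde v}$ is generic: its Weil--Deligne representation is a sum of absolutely irreducible $\mathtt r_i$, with $\mathtt r_i\not\cong\mathtt r_j,\mathtt r_j(1)$ for $i\ne j$. A \emph{refinement} $\sF$ is an ordering of the $\mathtt r_i$ at each $v|p$. It determines a standard parabolic subgroup $P=LN$ of $G_p$ and a supercuspidal representation $\pi$ of $L$.

Let $\bG$ be the product of one copy of $\GL_n$ for each pair $(v,\tau:F_{\widetilde v}\hookrightarrow E)$. Let $\bB\subset\bP$ be its upper triangular Borel subgroup and the parabolic subgroup corresponding to $P$. The $\bP$-orbits $O_w=\bP w\bB/\bB$ in the flag variety are indexed by the set $\sW^P$ of \emph{maximal} length coset representatives in the Weyl group, and the closure $\cS_w$ of $O_w$ is a Schubert variety. In bases adapted to $\sF$, the Hodge flags of $\rho$ define a point of an orbit $O_{w_\sF}$. We put $y:=w_\sF\bB\in\bG/\bB$. To $w\in\sW^P$ is attached the companion constituent $C(ww_0,\sF)$ of \cite[\S3.2.5]{BD}, where $w_0$ is the longest element. The representation $C(1,\sF)$ is locally algebraic.

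Let $\sK$ be a mixed Hodge module on the complex variety $\bG/\bB$, viewed as a $D$-module with its Hodge filtration. Then $\gr\sK$ is a coherent sheaf on $T^*(\bG/\bB)$, and we put
\[
\mu_y(\sK):=\dim_\C\big(\gr\sK\otimes\C(y,0)\big).
\]
This is the minimal number of generators at $y$ of $\sK$ as a filtered $D$-module. Let $\IC_w$ be the intersection cohomology module of $\cS_w$. Let $j_{w!}\co$ and $j_{w*}\co$ be the two standard extensions of the constant Hodge module on $O_w$.

\begin{theorem}[cf.\ Theorem \ref{main}]\label{intromain}
Assume Hypothesis \ref{TW}, that $\rho$ is generic potentially crystalline with distinct Hodge--Tate weights at all places above $p$, and that $\hS[\fm_\rho]^{\mathrm{lalg}}\cong C(1,\sF)^{\oplus m}$ with $m\geq1$. For every refinement $\sF$ and every $w\in\sW^P$,
\begin{align*}
\dim_E\Hom_{G_p}\big(C(ww_0,\sF),\ \hS^{\an}[\fm_\rho]\big)&=m\,\mu_y(\IC_w),\\
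\dim_E\Hom_L\big(\pi\otimes L(ww_0\cdot\lambda)_P,\ J_P(\hS^{\an}[\fm_\rho])\big)&=m\,\mu_y(j_{w!}\co).
\end{align*}
Here $J_P$ is Emerton's Jacquet functor and $L(ww_0\cdot\lambda)_P$ is the algebraic representation of $L$ of highest weight $ww_0\cdot\lambda$.
\end{theorem}

Thus, after division by $m$, these numbers depend only on $\bP$, $w$ and $w_\sF$.

\begin{corollary}[cf.\ Corollary \ref{cor}]\label{introcor}
The multiplicity of $C(ww_0,\sF)$ in the socle is non-zero if and only if $w\geq w_\sF$. In that case it equals $m$ if $\cS_w$ is smooth at $y$, and it is always at least $m$ times the Cohen--Macaulay type of $\cS_w$ at $y$. In particular it exceeds $m$ when $\cS_w$ is not Gorenstein at $y$.
\end{corollary}

The non-vanishing criterion was proved for $P$ a Borel subgroup by Breuil, Hellmann and Schraen \cite{BHS3}. Breuil and Ding \cite[Thm.~1.3]{BD} proved it when no two adjacent blocks of $L$ both have size greater than one. See \cite{Wu} and \cite{He} for non-regular weights and for Steinberg type. These results do not give the multiplicities. For $n=3$ and $\rho$ crystalline at $p$, multiplicities were obtained by Hellmann, Hernandez and Schraen \cite{HHS}, who identify the patching functor with a functor of Bezrukavnikov \cite{Bez} and expect this for all $n$. In their situation the patched modules are sums of structure sheaves or of dualizing sheaves. For general $P$ this is no longer true (Example \ref{ex}), and we use a different method.

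The local geometry of a patched Bernstein eigenvariety is modelled on a component $Y_w$ of a parabolic Steinberg variety, which is a family over the centre $\fz$ of the Levi subalgebra. The deformations over $\fz$ of a parabolic Verma module and of its dual give patched modules $\cM^!_w\subset\cM^*_w$ on $Y_w$. The first is the completed stalk of the sheaf of eigenforms. Similarly, the unipotent deformations of $j_{w!}\co$ and $j_{w*}\co$ give sheaves $\cN^!_w\subset\cN^*_w$. Theorem \ref{intromain} follows from the next result.

\begin{theorem}[cf.\ Theorem \ref{sheaves}]
For a suitable choice of tame level and of patched module, and after a formally smooth base change, the pair $\cM^!_w\subset\cM^*_w$ is isomorphic to $m$ copies of the pair $\cN^!_w\subset\cN^*_w$.
\end{theorem}

We now discuss the proof. By convolving with matrix coefficients of modules in category $\co$, we show that $\cM^!_w$ and $\cM^*_w$ are dual to each other (\S\ref{secdual}). The Hecke operators at the bad places reduce us to modules of rank one. If $\partial$ is the divisor of $\cM^*_w/\cM^!_w$, we then have
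\[
2[\cM^*_w]=[\omega_{Y_w}]+[\partial]
\]
in a local divisor class group. We prove that this group has no $2$-torsion, and that $\partial$ is determined by characteristic cycles. By Saito's theory, $\cN^*_w$ satisfies the same equation (\S\ref{secgeo}). The required cycles are computed in \S\ref{secapp}. There we use the argument of \cite{BHS3} on Bruhat intervals of length two, with Hilbert--Samuel multiplicities in place of smoothness of the eigenvariety. This is what removes the condition on $P$.

The idea of determining a patched module from its self-duality and a class group is due to Manning \cite{Mn}, in the mod $\ell$ cohomology of Shimura curves. Twisted Petersson pairings on the eigencurve are treated in \cite{Bel}. The relation between Hodge modules and sheaves on the Steinberg variety goes back to Tanisaki \cite{Tan}; see also \cite{Bez}, and \cite{DV,DM} for unipotent deformations.

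\numberwithin{theorem}{subsection}
\numberwithin{equation}{section}

\section{Preliminaries}

\subsection{General notation}\label{notation}

We keep the notation of the introduction and the normalizations of \cite[\S3.2.5]{BD}. The hypotheses of Theorem \ref{intromain} are in force throughout. Put $K:=\prod_{v|p}\GL_n(\co_{F_{\widetilde v}})$ and $\vartheta(g):={}^tg^{-1}$ for $g\in G_p$. We denote by $\bT$ the diagonal torus of $\bG$, and by $\fg,\mathfrak b,\fp,\mathfrak n$ the Lie algebras of $\bG$, $\bB$, $\bP$ and the unipotent radical of $\bP$. They are taken over $E$ or over $\C$ according to the context. We fix an embedding $E\hookrightarrow\C$.

The centre $\fz$ of the Levi subalgebra has coordinates $a_1,\dots,a_d$, one for each diagonal block of each factor of $\bG$. A \emph{wall} is a linear form $a_i-a_j$, where $i<j$ are blocks of the same factor. Let $b$ be the product of the walls. Put $\Lambda:=E[[a_1,\dots,a_d]]$, with maximal ideal $\fm_\Lambda$. A \emph{test ideal} of $\Lambda$ is an ideal of finite colength generated by homogeneous polynomials with rational coefficients, for instance $I_e:=(a_1^e,\dots,a_d^e)$.

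The poset $\sW^P$ is graded by the length $\lg$ \cite[Thm.~2.5.5]{BjBr}. Schubert varieties are normal with rational singularities. In type $A$ they are smooth in codimension two, and a singularity in codimension three is, up to a smooth factor, the cone over $\mathbb P^1\times\mathbb P^1$ \cite{Mv,Co}. We also need the following known fact (cf.\ \cite{Gu}).

\begin{lemma}\label{ML}
Let $X,X'$ be finite modules over a complete noetherian local ring with maximal ideal $\fm$. If $X/\fm^eX\cong X'/\fm^eX'$ for all $e$, then $X\cong X'$.
\end{lemma}
\begin{proof}
The modules $\Hom(X,X'/\fm^eX')$ have finite length, so they form a Mittag-Leffler system. Hence some map $X\to X'$ is surjective modulo $\fm$, and thus surjective. By symmetry there is a surjection $X'\to X$, and a surjective endomorphism of $X$ is bijective.
\end{proof}

\subsection{Deformations of parabolic Verma modules}\label{verma}

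For $w\in\sW^P$ let $\Delta_w:=U(\fg)\otimes_{U(\fp)}L(ww_0\cdot\lambda)_P$. Let $L_w$ be its simple quotient and $\nabla_w$ its dual in category $\co$. Define $\nu:\fp\to\Lambda$ by $\nu(\xi)=\sum a_i\mathrm{tr}(\xi_i)$, where the $\xi_i$ are the diagonal blocks of $\xi$.

Let $\sC$ be the category of finite length $U(\fg)\otimes\Lambda$-modules whose constituents are among the $L_w$, and on which the operators $\xi-\nu(\xi)$, $\xi\in\fp$, integrate to an algebraic action of $\bP$. We let $P$ act on $M\in\sC$ by this algebraic action multiplied by the character $l\mapsto\exp(\sum a_i\tau_i(\log\det l_i))$. Here $\tau_i$ is the embedding attached to the $i$th block, and $\log$ vanishes on the uniformizers chosen in \cite{BD}. This action integrates the given action of $\fp$.

Let $M^*$ be the direct sum of the $E$-duals of the generalized weight spaces of $M$, with the contragredient action of $\fg$ and the transposed action of $\Lambda$. Its twist $M^\vee$ by $\vartheta$ lies in $\sC$. In particular the opposite parabolic $P^-=LN^-$ acts on $M^*$.

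Put $\widetilde\Delta_w:=U(\fg)\otimes_{U(\fp)}(L(ww_0\cdot\lambda)_P\otimes\Lambda)$, where $\fp$ acts on $\Lambda$ through $\nu$. Let $\widetilde\nabla_w$ be its dual, formed with $\Lambda$-duals of weight spaces. Since $\Lambda/I_e$ is Gorenstein,
\begin{equation}\label{vermadual}
(\widetilde\Delta_w/I_e)^\vee\cong\widetilde\nabla_w/I_e.
\end{equation}
The contravariant form gives a map $\widetilde\Delta_w\to\widetilde\nabla_w$, whose reduction modulo $\fm_\Lambda$ has image $L_w$. By Jantzen's formula \cite{Ja}, its determinant on each weight space is a unit times a product of walls. So it is injective, and its cokernel $Q_w$, which is finitely generated over $U(\fg)\otimes\Lambda$, is killed by a power of $b$.

\section{Duality on patched Bernstein eigenvarieties}\label{secdual}

In \S\ref{patch} we add two structures to the patched module. In \S\ref{jacquet} we define the patching functor on $\sC$, and in \S\ref{duality} we show that it commutes with duality.

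\subsection{Self-dual patched modules}\label{patch}

We enlarge the finite set of bad places, all of which split in $F$, and we shrink $U^p$. We arrange that $U_v$ is a principal congruence subgroup at each bad $v\nmid p$, and that $G(F^+)$ acts freely on $G(\mathbb A^\infty_{F^+})/U^pK$. We return to the original level in Theorem \ref{main}; until then $m$ refers to the new level. Let $\cH$ be the tensor product of the Hecke algebras $E[U_v\backslash G(F_v^+)/U_v]$ over the bad $v\nmid p$.

The patching construction (\cite[\S2]{CEGGPS}, \cite[\S3]{BHS1}, \cite[\S3.3]{BD}) gives a local morphism $S_\infty=\co_E[[s_1,\dots,s_q]]\to R_\infty$ and an $R_\infty[G_p]$-module $M_\infty$ which is finite projective over $S_\infty[[K]]$. Put
\[
M_e:=M_\infty/(s_1^e,\dots,s_q^e),\qquad V_e:=\Hom^{\rm cont}_{\co_E}(M_e,E).
\]
Then $V_1=\hS_{\overline\rho}$. For a function $\phi$ on $G_p$ write $\mathsf L_g\phi:=\phi(g^{-1}\cdot)$ and $\mathsf R_g\phi:=\phi(\cdot\,g)$. Let $\cC_c$ denote continuous functions with compact support.

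\begin{proposition}\label{star}
The module $M_\infty$ can be constructed with the following properties.

(1) The algebra $\cH$ acts on $M_\infty[1/p]$, commuting with $R_\infty[G_p]$ and inducing its usual action on $V_1$.

(2) For each $e$ there is a bilinear map $\star:M_e\times\cC_c(G_p,E)\to V_e$, which is $R_\infty$-linear in the first variable, such that
\[
(\vartheta(g)x)\star\mathsf L_g\phi=x\star\phi,\qquad x\star\mathsf R_g\phi=g(x\star\phi).
\]
For each open $H\subset K$ it induces an isomorphism of Banach spaces $M_e^\vartheta\otimes_{\co_E[[H]]}\cC(H,E)\cong V_e$.
\end{proposition}
\begin{proof}
Step 1. The group $G$ is the unitary group of a diagonal hermitian form. Entrywise conjugation is therefore an automorphism $\theta$ of $G$ over $F^+$. At a split place it is conjugate to $g\mapsto{}^tg^{-1}$. At an inert place, $U_v$ is the stabilizer of a lattice which is self-dual up to a scalar. The conjugate lattice is isometric to it, so $\theta(U_v)$ is conjugate to $U_v$. At almost all places the conjugating element can be taken in $U_v$. Hence there is $\beta\in G(\mathbb A_{F^+}^\infty)$ such that $g\mapsto\beta^{-1}\theta(g)\beta$ preserves $U^p$ and is the transpose inverse at every split place.

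Step 2. Let $\mathcal Q$ be a set of Taylor--Wiles places as in \cite[\S\S5--6]{Th}. At $v\in\mathcal Q$ the level consists of the integral matrices which are block upper triangular modulo $\varpi_{\widetilde v}$, with two blocks, and whose second block has trivial determinant in a certain quotient of the multiplicative group of the residue field. Let $D$ be the product of these quotients. Let $\gamma$ be the adele equal to the block scalar matrix $\mathrm{diag}(1,\varpi_{\widetilde v})$ at $v\in\mathcal Q$ and to $1$ elsewhere. Then $g\mapsto\gamma\,{}^tg^{-1}\gamma^{-1}$ preserves the level at $\mathcal Q$. So $\iota(x):=\theta(x)\beta\gamma^{-1}$ is a bijection of the adelic quotient $X$ with this tame level and infinite level at $p$. It satisfies $\iota(xg)=\iota(x)\vartheta(g)$ for $g\in G_p$.

For $H\subset K$ open, $\iota$ matches the natural bases of $\co_E[X/\vartheta H]$ and $\co_E[X/H]$. This defines a perfect pairing $\langle\ ,\ \rangle_H$ between these modules, and:
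\begin{itemize}
\item[(a)] $\langle\vartheta(g)x,gx'\rangle_{gHg^{-1}}=\langle x,x'\rangle_H$ whenever $gHg^{-1}\subset K$;
\item[(b)] for $H'\subset H$, projection is adjoint to transfer.
\end{itemize}
At a split place away from $p$, the adjoint of a double coset operator is obtained by applying $g\mapsto\gamma\,{}^tg\gamma^{-1}$, which fixes diagonal matrices. So the good Hecke operators and the diamond operators are self-adjoint. So is Thorne's operator $\mathrm{pr}$ \cite[\S5]{Th}, which is a polynomial in commuting double coset operators of diagonal matrices. The modules to be patched are obtained by localizing at a maximal ideal of the good Hecke algebra and taking the summand on which $\mathrm{pr}$ is invertible. They therefore inherit perfect pairings satisfying (a) and (b). These are bilinear for the global deformation ring, which acts through the Hecke algebra.

Step 3. Replace each pairing by the perfect $\co_E[D]$-valued pairing $\sum_{\delta\in D}\langle\delta^{-1}x,x'\rangle\delta$, and adjoin the framing variables. We patch along an ultrafilter, as in \cite[\S9]{Sch}. For a fixed $H$ and a fixed finite quotient of $S_\infty$, the modules are free of bounded rank. Thus perfect pairings, the operators coming from $\cH$, and all identities between them pass to the ultralimit. This gives (1). It also gives perfect $R_\infty$-bilinear pairings $(M_\infty)_{\vartheta H}\times(M_\infty)_H\to S_\infty$ satisfying (a) and (b). The $\co_E$-dual of $S_\infty/(s_1^e,\dots,s_q^e)$ is free of rank one over this ring. Composing with a generator, we get perfect $\co_E$-valued pairings on the coinvariants of $M_e$.

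Step 4. Put $x\star1_{gH}:=\langle\vartheta(g)^{-1}x,\cdot\rangle_H\in V_e^H$. By (b) this extends additively to locally constant functions. Since the pairings are integral, it extends to continuous functions. The two identities follow from the definition and from (a). Modulo a power of $p$, the map in (2) on unit balls is the direct limit, over normal open $H'\subset H$, of the isomorphisms given by $\langle\ ,\ \rangle_{H'}$.
\end{proof}

\subsection{Jacquet--Emerton modules}\label{jacquet}

Fix $e$ and put $V:=V_e$. For $M\in\sC$ let $\HH(M):=\Hom_{U(\fg)}(M,V^{\an})$. It is a smooth representation of $P$ via $(gf)(v)=gf(g^{-1}v)$, with a commuting action of $R_\infty\otimes\Lambda$. Since $M_e$ is finite projective over $\co_E[[K]]$, the functor $\Hom_{U(\fg)}(-,V^{\an})$ is exact on finitely generated $U(\fg)$-modules \cite[Lemma~5.2.5]{BHS3}.

From now on $H$ denotes a principal congruence subgroup of $K$ of level a power of $p$, with Iwahori decomposition $H=H^-H_LH^+$ and associated rigid analytic group $\mathbb H$ over $\Q_p$. Let $\HH_H(M)\subset\HH(M)$ be the Banach space of maps with $\mathbb H$-analytic values. By Proposition \ref{star},
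\begin{equation}\label{banach}
\HH_H(M)=M_e^\vartheta\otimes_{\co_E[[H]]}\Hom_{U(\fg)}(M,\cC^{\an}(\mathbb H,E)).
\end{equation}
Let $z\in L$ be the central element given at each place by the block scalar matrix $\mathrm{diag}(\dots,p^2,p,1)$. Let $\alpha$ be the scalar by which it acts on $\pi$.

\begin{lemma}\label{riesz}
The coinvariants $\HH(M)_N$ are the direct sum of an admissible $L$-representation $J(M)$, on which $z-\alpha$ is locally nilpotent, and of a representation on which $z-\alpha$ is bijective. The functor $J$ is exact, and the projection $\HH_H(M)\to J(M)^{H_L}$ is continuous and surjective.
\end{lemma}
\begin{proof}
This is the usual contraction argument (cf.\ \cite[\S4.2]{Em}). For $f\in\HH(M)^{H\cap P}$ let $Uf$ be the average of $nzf$ over $n\in H^+$. The map $\HH(M)^{H\cap P}\to(\HH(M)_N)^{H_L}$ is surjective and carries $U$ to $z$. Its kernel consists of the vectors killed by a power of $U$. An element of $\HH_H(M)$ is fixed by $H\cap P$, because its orbit map is both rigid analytic and locally constant.

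Let $n$ run through representatives of $H^+/zH^+z^{-1}$. For $h\in H^-$ write $hn'=nk$, with $n'\in H^+$ and $k\in H^-H_L$ depending analytically on $h$. The $n'$ are again a set of representatives. So $h\big((Uf)(v)\big)$ is the average of
\[
nz\,(z^{-1}kz)\,f(z^{-1}n'^{-1}v).
\]
Conjugation by $z^{-1}$ contracts $H^-$, so $U$ improves the radius of analyticity along $H^-$. Hence every $f\in\HH(M)^{H\cap P}$ is sent into $\HH_H(M)$ by a power of $U$. Moreover $U$ is compact on $\HH_H(M)$: by (\ref{banach}) and $H\cap P$-invariance, an element of this space is given by finitely many analytic functions on the polydisc $\mathbb H^-$, and $U$ factors through restriction to smaller polydiscs. Therefore $(\HH(M)_N)^{H_L}=\HH_H(M)[U^{-1}]$, and the Riesz decomposition at $\alpha$ gives the statement. The functor $J$ is exact as a direct summand of an exact functor.
\end{proof}

The proof also identifies $J(M)$ with the generalized $\alpha$-eigenspace of $z$ in Emerton's finite slope part of $\HH(M)^{H^+}$. Let $J(M)_\pi$ be the finite length direct summand of $J(M)$ whose constituents are isomorphic to $\pi$. Let $\sigma$ be the type of $\pi$ on $L\cap K$ used in \cite[\S3.1.1]{BD}; it occurs once in $\pi$. Let $\fm_\infty\subset R_\infty[1/p]$ be the maximal ideal given by $\rho$, and put
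\[
A:=R_\infty[1/p]^\wedge_{\fm_\infty}\widehat\otimes_E\Lambda,\qquad S:=\Lambda[[s_1,\dots,s_q]].
\]
We define
\[
\cM_e(M):=\Hom_E\big(\Hom_{L\cap K}(\sigma,J(M)_\pi)[\fm_\infty^\infty],E\big),\qquad\cM(M):=\varprojlim_e\cM_e(M).
\]
These are exact covariant functors from $\sC$ to $A$-modules with a commuting action of $\cH$. The space $\cM_e(M)=\cM(M)/(s_1^e,\dots,s_q^e)$ is finite dimensional, so $\cM(M)$ is finite over $S$. Finally put
\[
\cM^!_w:=\varprojlim_e\cM(\widetilde\Delta_w/I_e),\qquad\cM^*_w:=\varprojlim_e\cM(\widetilde\nabla_w/I_e).
\]
By right exactness, their quotients by a test ideal $I$ are $\cM(\widetilde\Delta_w/I)$ and $\cM(\widetilde\nabla_w/I)$. In particular they are finite over $S$.

\subsection{Matrix coefficients and duality}\label{duality}

\begin{theorem}\label{dual}
For $M\in\sC$ there is an isomorphism of $A$-modules $\cM_e(M^\vee)\cong\Hom_E(\cM_e(M),E)$.
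\end{theorem}
\begin{proof}
Step 1. For $v\in M$ and $\ell\in M^*$ define a locally analytic function on the open set $N^-P\subset G_p$ by
\[
c_{v,\ell}(ng):=(n^{-1}\ell)(gv),\qquad n\in N^-,\ g\in P.
\]
It is rigid analytic on $\mathbb H$. We have $\mathsf R_gc_{v,\ell}=c_{gv,\ell}$ for $g\in P$ and $\mathsf L_gc_{v,\ell}=c_{v,g\ell}$ for $g\in P^-$. By the Poincar\'e--Birkhoff--Witt theorem, its Taylor expansion at $1$ is the linear form $u\mapsto\ell(uv)$ on $U(\fg)$. By translation, the right and left derivatives of $c_{v,\ell}$ along $X\in\fg$ are everywhere $c_{Xv,\ell}$ and $c_{v,X\ell}$.

For $x\in M_e$ and $\phi\in\cC_c^\infty(N^-P)$ we thus obtain
\[
f_{x,\ell,\phi}:=\big[v\mapsto x\star(\phi\,c_{v,\ell})\big]\in\HH(M),\qquad gf_{x,\ell,\phi}=f_{x,\ell,\mathsf R_g\phi}\quad(g\in P).
\]

Step 2. We claim that the $f_{x,\ell,1_H}$ span a dense subspace of $\HH_H(M)$. By (\ref{banach}) it is enough to approximate a map $\psi\in\Hom_{U(\fg)}(M,\cC^{\an}(\mathbb H,E))$ by maps $c_{\cdot,\ell}$. The cocharacter sending $p$ to $z$ grades $M$, with finite dimensional pieces $M_j$. It is defined over $\Q_p$, so $\cC^{\an}(\mathbb H,E)$ has an orthonormal basis of monomials which are homogeneous for its conjugation action. Let $\ell_j\in M^*$ be the linear form which equals $v\mapsto\psi(v)(1)$ on $M_j$ and vanishes on the other pieces. For homogeneous $v$, comparison of Taylor expansions shows that the $c_{v,\ell_j}$ are the homogeneous components of $\psi(v)$. Hence $\psi=\sum_jc_{\cdot,\ell_j}$, which proves the claim.

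Step 3. Let $\xi$ be in the smooth dual $J(M)_\pi^\sim$ of $J(M)_\pi$. By Lemma \ref{riesz} we may view it as an $N$-invariant linear form on $\HH(M)$ which is continuous on each $\HH_H(M)$. Define
\[
T_\phi(\xi)(\ell):=\big[x\mapsto\xi(f_{x,\ell,\phi})\big]\in V.
\]
By Proposition \ref{star}, acting on this vector by $g\in G_p$ replaces $\phi c_{\cdot,\ell}$ by $\mathsf L_{\vartheta(g)}(\phi c_{\cdot,\ell})$. For $g$ near $1$ the latter depends analytically on $g$, in a Banach space of maps with a fixed support and radius of analyticity. So the vector is locally analytic, and differentiation gives $T_\phi(\xi)\in\HH(M^\vee)$. The map $T_\phi$ is $R_\infty\otimes\Lambda$-linear, and for $g\in P$ we have
\begin{equation}\label{equiv}
g\,T_\phi(\xi)=T_{\mathsf L_{\vartheta(g)}\phi}(\xi),\qquad T_{\mathsf R_g\phi}(\xi)=T_\phi(g^{-1}\xi).
\end{equation}
It follows that the image of $T_\phi(\xi)$ in $\HH(M^\vee)_N$ depends only on the function
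\[
\overline\phi(l):=\int_{N^-}\int_N\phi(n^-ln)\,dn\,dn^-
\]
on $L$. Let $T(\xi)$ be this image when $\overline\phi=1_{H_L}/\mathrm{vol}(H_L)$, where $H_L$ fixes $\xi$. It is independent of the choice of a compact open subgroup fixing $\xi$. Under $\phi\mapsto\overline\phi$, both $\mathsf R_l$ and $\mathsf L_{\vartheta(l)}$ become the corresponding translations on $L$ multiplied by the modulus $\delta_P(l)$. These factors cancel in (\ref{equiv}), which gives $l\,T(\xi)=T(\vartheta(l)\xi)$. By the Gelfand--Kazhdan theorem $(\pi^\sim)^\vartheta\cong\pi$. We therefore have an $L$-equivariant map
\[
T:(J(M)_\pi^\sim)^\vartheta\longrightarrow J(M^\vee)_\pi.
\]

Step 4. We show that $T$ is injective. The averages over $n\in H^+$ of $\mathsf L_{\vartheta(nz)}1_H$ and of $\mathsf R_{nz}1_H$ both equal $\delta_P(z)1_{H^-H_Lz^{-1}H^+}$. So (\ref{equiv}) gives
\[
UT_{1_H}(\xi)=T_{1_H}(z^{-1}\xi).
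\]
Suppose that $\xi$ is fixed by $H_L$ and that $T(\xi)=0$. Then a power of $U$ kills $T_{1_H}(\xi)$, so $T_{1_H}(z^{-j}\xi)=0$ for some $j$. This says that $z^{-j}\xi$ kills every $f_{x,\ell,1_H}$. By Step 2 and Lemma \ref{riesz} it kills $J(M)^{H_L}$, so $\xi=0$.

Exchanging $M$ and $M^\vee$ and comparing lengths, we see that $T$ is bijective. Both $\sigma$ and $(\sigma^\sim)^\vartheta$ occur once in $\pi$. On finite length representations with all constituents $\pi$, the two exact functors that they define are thus pro-represented by the projective cover of $\pi$, and are isomorphic. Applying $\Hom_{L\cap K}(\sigma,-)$ to $T$ and localizing at $\fm_\infty$ proves the theorem.
\end{proof}

\section{The geometry of the local models}\label{secgeo}

In this section everything, including $\Lambda$ and $\sC$, is over $\C$. We prove a uniqueness statement for pairs of dual rank one modules on the local models, and we construct such pairs by Hodge theory.

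\subsection{Analysis in codimension one}\label{codim1}

Following \cite[\S5]{BD}, consider
\[
Y:=\{(g\bB,x)\in\bG/\bB\times(\fz\oplus\mathfrak n)\mid x\in\mathrm{Ad}(g)\mathfrak b\}\xrightarrow{\ \kappa\ }\fz.
\]
The scheme $X_P$ of \emph{loc.\ cit.}\ is $\bG\times^{\bP}Y$. The part $Y_w^\circ$ of $Y$ above $O_w$ is a vector bundle of total dimension $\dim\bG/\bB+d$, and $\kappa$ is linear and surjective on its fibres \cite[Prop.~5.2.1, Rem.~5.2.3]{BD}. For a linear subspace $\fs\subset\fz$, let $Y_{w,\fs}$ be the reduced closure of $Y_w^\circ\cap\kappa^{-1}(\fs)$. These are the irreducible components of $\kappa^{-1}(\fs)$, and they have dimension $\dim\bG/\bB+\dim\fs$. We put $Y_w:=Y_{w,\fz}$ and $Z_w:=Y_{w,0}$. The latter is the conormal variety of $\cS_w$.

The variety $Y_{w,\fs}$ contains $(y,0)$ exactly when $w\geq w_\sF$. Let $\mathcal U:=w_\sF\bB^-\bB/\bB$. A suitable cocharacter of $\bT$, combined with a high power of the scaling of $x$, contracts the affine variety $Y_{w,\fs}|_{\mathcal U}$ to $(y,0)$. Its coordinate ring is thus a positively graded domain, so its completion at $(y,0)$ is a domain.

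Let $R$ be a power series ring over $\widehat\co_{Y,(y,0)}$, in as many variables as needed. It is a $\Lambda$-algebra via $\kappa$. For $w\geq w_\sF$ let $R_w$ be the quotient domain defined by $Y_w$, and $\fq_w\subset R$ the prime defined by $Z_w$.

\begin{lemma}\label{R1}
The variety $Y_w$, and hence the ring $R_w$, is regular in codimension one.
\end{lemma}
\begin{proof}
It is smooth where $b\neq0$ \cite[Prop.~5.2.9]{BD}. So it suffices to show that each wall $a_i-a_j$ cuts out a generically reduced divisor.

Suppose first that $\bP$ is a maximal parabolic subgroup of one general linear group. Up to the centre of $\fg$, this divisor is the characteristic cycle of $\Delta_w$ \cite[Rem.~5.4.6, Prop.~5.4.8]{BD}. In this case $\Delta_w$ is multiplicity free \cite{BC}, and the characteristic cycle of $L_u$ is $[Z_u]$ \cite{BFL}. The assertion follows.

In general, each component of the divisor is some $Y_{u,\fs}$ with $\fs=\ker(a_i-a_j)$. We may therefore restrict to the open set where no other wall vanishes. A point of $\bG\times^\bP Y$ consists of a partial flag, a full flag and an endomorphism $x$ preserving both. On this open set the factorization of the characteristic polynomial of $x$ splits the underlying bundle canonically. There is one summand for the pair $\{i,j\}$, and one for each other block, on which $x$ is scalar. The full flag amounts to a full flag on each summand together with a locally constant shuffle. Thus each component is locally the product of a smooth variety and of a component for the maximal parabolic with blocks $i,j$, compatibly with $a_i-a_j$. This reduces us to the first case.
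\end{proof}

\subsection{Divisor classes}

For any $v\leq w$ in the Weyl group, put $K_{v,w}:=\overline{\bB w\bB/\bB}\cap\bB^-v\bB/\bB$. It is a normal affine variety of dimension $\lg(w)-\lg(v)$, contracted to the point $v$ by a $\mathbb G_m$-action. The standard chart of the Schubert variety at $v$ is the product of $K_{v,w}$ and an affine space. The next lemma can also be deduced from a recent theorem of Dou \cite[Thm.~1.2]{Dou}; we give a direct proof.

\begin{lemma}\label{schubert}
Every \'etale double cover of the regular locus of $K_{v,w}$ is trivial.
\end{lemma}
\begin{proof}
We use induction on $k:=\lg(w)-\lg(v)$. If $k\leq3$, then $K_{v,w}$ is an affine space or the cone over $\mathbb P^1\times\mathbb P^1$ (\S\ref{notation}), and its regular locus is simply connected.

Let $k\geq4$ and suppose that there is a connected double cover. Extend it to a finite normal cover $K'\to K_{v,w}$. At a point other than $v$, the germ of $K_{v,w}$ is, up to smooth factors, the germ at $u$ of some $K_{u,w}$ with $u>v$. By induction $K'$ is \'etale away from $v$. It has a single point above $v$, since otherwise it would be \'etale over the contractible space $K_{v,w}$.

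For $v<u<w$ the cover is trivial over the connected variety $K_{v,u}\setminus\{v\}$. If $\lg(u)-\lg(v)\geq2$ this holds by induction and normality, and the remaining case follows by restriction. The sets of two sections so obtained form a local system on the order complex of the open Bruhat interval $(v,w)$. This complex is a sphere of dimension $k-2\geq2$ \cite[\S2.7]{BjBr}, so the local system is trivial. Hence the cover is trivial over $\partial K\setminus\{v\}$, where $\partial K:=\bigcup_{u<w}K_{v,u}$.

Now $\partial K$ is the zero set of one function, an extremal Pl\"ucker coordinate. By Grothendieck's connectedness theorem \cite[XIII, 2.1]{SGA2}, a hypersurface in a complete local domain of dimension at least three has connected punctured spectrum. Applied to $K'$ at its point above $v$, this is a contradiction.
\end{proof}

\begin{proposition}\label{torsion}
For $w\geq w_\sF$, the divisor class group of the normalization of $R_w$ has no $2$-torsion.
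\end{proposition}
\begin{proof}
We first show that an \'etale double cover of the regular locus of $Y_w|_{\mathcal U}$ is trivial. Let $\cS'\subset\cS_w$ be the union of the $\bP$-orbits of codimension at most one. The variety $Y_w$ is smooth along the zero section over $\cS'$ \cite[Cor.~5.3.4, Rem.~5.3.5]{BD}. The complement of $\cS'$ in the regular locus of $\cS_w$ has codimension at least two. By Lemma \ref{schubert} the cover is therefore trivial on the zero section over $\cS'\cap\mathcal U$. Hence it is trivial on the vector bundle $Y_w^\circ|_{\mathcal U}$, which is open and dense, and so it is trivial.

Let $B$ be the normalization of the coordinate ring of $Y_w|_{\mathcal U}$, with the extra variables of $R$ adjoined in degree one. It is a positively graded normal domain, and its completion $\widehat B$ is the normalization of $R_w$. We have just shown that an element of $B$ with even divisor is a square.

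Let $\mathfrak d$ be a divisorial ideal of $\widehat B$ whose reflexive square is a principal ideal $(g)$. Let $\epsilon$ be the Euler derivation of the grading, and put
\[
\epsilon'(\eta):=\epsilon(\eta)-\eta\,\frac{\epsilon(g)}{2g}.
\]
Localizing at primes of height one shows that $\epsilon'$ preserves $\mathfrak d$. By the Leibniz rule it preserves each $\fm^k\mathfrak d$, where $\fm$ is the maximal ideal. Its eigenvalues on $\fm^k\mathfrak d/\fm^{k+1}\mathfrak d$ are obtained from those on $\mathfrak d/\fm\mathfrak d$ by adding integers $\geq k$. So each generalized eigenspace in $\mathfrak d/\fm^k\mathfrak d$ stabilizes as $k$ grows, and $\epsilon'$ has an eigenvector $\eta\neq0$ in $\mathfrak d$. Then $\eta^2/g\in\widehat B$ is an eigenvector of $\epsilon$, and so it is a homogeneous element of $B$. Its divisor is even, so it is a square. Hence $g$ is a square and $\mathfrak d$ is principal.
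\end{proof}

Let $\omega$ be the canonical module of $R_w$. By a \emph{dual pair} we mean an inclusion $\cA^!\subset\cA^*$ of maximal Cohen--Macaulay $R_w$-modules of rank one such that $\cA^*\cong\Hom(\cA^!,\omega)$ and such that the quotient $\mathcal Q:=\cA^*/\cA^!$ is killed by a power of $b$.

\begin{theorem}\label{rigid}
A dual pair is determined up to isomorphism by the integers $\len(\mathcal Q/I\mathcal Q)_{\fq_v}$, where $v\geq w_\sF$ and $I$ runs through the test ideals.
\end{theorem}
\begin{proof}
The modules $\cA^!$ and $\cA^*$ satisfy Serre's condition $S_2$. By Lemma \ref{R1} they are divisorial modules over the normalization of $R_w$, and $\cA^!=\cA^*(-\partial)$, where $\partial$ is the cycle of $\mathcal Q$. Every component of $\partial$ is a $Y_{u,\fs}$, with $\fs$ the kernel of a wall $a$.

Fix $a$, and let $k_u$ be the coefficient of $Y_{u,\fs}$ in $\partial$. Complete $a$ to rational linear coordinates $a,c_1,\dots,c_{d-1}$ on $\fz$, and choose $h$ with $b^h\mathcal Q=0$. Lech's formula and the associativity formula for multiplicities \cite[Thms.~14.12, 14.7]{Mat} give
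\[
\lim_{e\to\infty}e^{1-d}\len\big(\mathcal Q/(a^h,c_1^e,\dots,c_{d-1}^e)\big)_{\fq_v}=\sum_uk_u\,e_{u,v}.
\]
Here $e_{u,v}$ is the Hilbert--Samuel multiplicity of $(c_1,\dots,c_{d-1})$ on $Y_{u,\fs}$ along $Z_v$. It vanishes unless $u\geq v$, and $e_{v,v}>0$. This triangular system determines the $k_u$, and hence $\partial$.

The duality says that $2[\cA^*]=[\omega]+[\partial]$. By Proposition \ref{torsion} this determines $\cA^*$, and with it the submodule $\cA^*(-\partial)$.
\end{proof}

\subsection{Hodge modules and characteristic cycles}\label{hodge}

Let $\Gamma_\lambda$ be the functor of global sections on $\bG/\bB$, after twisting by the line bundle whose space of sections is $L_{w_0}$. By the Beilinson--Bernstein theorem it is exact and faithful on $D$-modules. It sends $j_{w!}\co$, $j_{w*}\co$, $\IC_w$ to $\Delta_w$, $\nabla_w$, $L_w$ (cf.\ \cite[\S A.2]{BD}). Let $\Ch_v$ be the additive function on $\sC$ whose value on $L_w$ is the multiplicity of $Z_v$ in the characteristic cycle of $\IC_w$.

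We use the following results of Saito \cite{Sa1,Sa2} on mixed Hodge modules $\sK$ on a smooth variety of dimension $c$. The functor $\gr$ is exact. The sheaf $\gr\sK$ is Cohen--Macaulay of dimension $c$. For the dual module $\mathbb D\sK$, the sheaf $\gr\mathbb D\sK$ is locally isomorphic to $\mathcal Ext^c(\gr\sK,\co)$. (The usual sign on the cotangent bundle does not change the isomorphism class of a graded module.)

\begin{proposition}\label{N}
For $w\geq w_\sF$ there is a dual pair $\cN_w^!\subset\cN_w^*$ over $R_w$ with the following properties.

(1) Modulo $\fm_\Lambda$, the inclusion becomes the pullback to $R/\fm_\Lambda R$ of the natural map $\gr j_{w!}\co\to\gr j_{w*}\co$.

(2) For $v\geq w_\sF$ and every test ideal $I$, the length of $(\cN^*_w/\cN^!_w)/I$ at $\fq_v$ is $\Ch_v(Q_w/IQ_w)$.
\end{proposition}
\begin{proof}
Step 1. Let $\mathcal X:=\bG/[\bB,\bB]$, which is a $\bT$-torsor over $\bG/\bB$. We denote pullback to $\mathcal X$ by a tilde, so that $\widetilde Y\subset T^*\mathcal X$. The group $\bP$ acts transitively on $\widetilde O_w$, with unipotent stabilizers. This gives a map $f$ from $\widetilde O_w$ to the torus $\bP/[\bP,\bP]=\mathbb G_m^d$.

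For a test ideal $I$ let $\cL_I$ be the unipotent (logarithm) variation of mixed Hodge structure on this torus with fibre $\Lambda/I$. Its $D$-module is $\co\otimes(\Lambda/I)\,t_1^{a_1}\cdots t_d^{a_d}$, filtered by the degree in the $a_i$, and each $a_i$ is a morphism up to a Tate twist. The inclusion $j:\widetilde O_w\to\mathcal X$ is affine \cite[\S A.2]{BD}, so $j_!$ and $j_*$ are exact. For $?\in\{!,*\}$ put
\[
\sK^?_I:=j_?f^*\cL_I,\qquad\cN^?:=\bigoplus_k\varprojlim_I\gr_k\sK^?_I .
\]
The limit is stationary in each degree. By exactness, $\cN^?/I\cN^?=\gr\sK^?_I$, and $\cN^?$ is flat over $\C[a_1,\dots,a_d]$ by the local criterion. By the graded Nakayama lemma it is coherent on $T^*\mathcal X\times\fz$. By Saito's theorem it is Cohen--Macaulay of dimension $\dim\mathcal X+d=\dim\widetilde Y$.

Step 2. We determine the support. The group $\bP\times\bT$ acts on $\mathcal X$, and $f$ is equivariant for a homomorphism $\chi:\bP\times\bT\to\mathbb G_m^d$. By smooth base change, the pullback of $\sK^?_I$ under the action map is $(\chi^*\cL_I\boxtimes\sK^?_I)/(a_i\otimes1-1\otimes a_i)_i$. As a filtered $\co$-module this is $\co\boxtimes\sK_I^?$. So $\bP\times\bT$ acts algebraically on $\sK^?_I$, preserving the Hodge filtration. The derivative of this action differs from the action by vector fields by the character $\sum a_i\,d\chi_i$.

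Taking symbols, we find that $\cN^?$ lives on $\widetilde Y$ and that the $a_i$ act through $\kappa$. (We suppress a global sign, which changes no test ideal.) We also find that the diagonal part of $\mathrm{Ad}(g^{-1})x$ equals $w^{-1}\kappa(x)$ on the support. The only component of $\widetilde Y$ on which this equation holds is $\widetilde Y_w$ \cite[Lemma~5.2.6]{BD}. Over $\widetilde O_w$, the formula for the direct image under a closed immersion shows that $\cN^!=\cN^*$ is a line bundle on $\widetilde Y_w^\circ$. Cohen--Macaulay sheaves have no embedded points. So both sheaves are torsion free of rank one on $\widetilde Y_w$, and $\cN^!\to\cN^*$ is injective.

We define $\cN^?_w$ by completing at a point above $(y,0)$ and extending scalars to $R$. Property (1) is clear.

Step 3. The variation $\cL_{I_e}$ is self-dual up to a Tate twist, so $\mathbb D\sK^!_{I_e}$ is a Tate twist of $\sK^*_{I_e}$. The sequence $a_1^e,\dots,a_d^e$ is regular on $\cN^!_w$. Saito's duality therefore gives $\cN^*_w/I_e\cong\Hom(\cN^!_w,\omega)/I_e$ for every $e$. By Lemma \ref{ML}, $\cN^*_w\cong\Hom(\cN^!_w,\omega)$.

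Step 4. The functor $\Gamma_\lambda$ extends to successive extensions of $D$-modules pulled back from $\bG/\bB$ to $\mathcal X$, by taking a generalized eigenspace for the right action of $\mathrm{Lie}\,\bT$ on global sections. It remains exact and faithful (cf.\ \cite[\S3]{BB}). By Step 2, $\Gamma_\lambda\sK^?_I$ lies in $\sC$. It is flat over $\Lambda/I$, with reduction $\Delta_w$ or $\nabla_w$.

The highest graded piece of $\Gamma_\lambda\sK^!_I$ for the centre of the Levi subgroup is then $L(ww_0\cdot\lambda)_P\otimes\Lambda/I$. This gives a map $\widetilde\Delta_w/I\to\Gamma_\lambda\sK^!_I$. It is an isomorphism modulo $\fm_\Lambda$, hence an isomorphism. Dually $\Gamma_\lambda\sK^*_I\cong\widetilde\nabla_w/I$. The natural map between them is non-zero modulo $\fm_\Lambda$, so it is a unit times the map of \S\ref{verma}. Thus $\Gamma_\lambda$ sends the cokernel of $\sK^!_I\to\sK^*_I$ to $Q_w/IQ_w$.

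The associated graded of this cokernel is $(\cN^*/\cN^!)/I$, which proves (2). Finally, a power of $b$ that kills $Q_w$ kills all these cokernels, and hence kills $\cN^*/\cN^!$.
\end{proof}

\section{Applications}\label{secapp}

We compute the cycles of the patched modules, and then combine the two previous sections.

\subsection{Automorphy cycles}

Let $\Omega$ be the Bernstein component of $\pi$. Consider the coherent sheaf on the patched Bernstein eigenvariety $\mathcal E^\infty_{\Omega,ww_0\cdot\lambda}(\overline\rho)$ of \cite[\S3.3]{BD}. Its definition involves a tensor factor of locally analytic functions on the maximal compact subgroup of the centre of $L$. The generalized eigenspace of the trivial character in this factor is the continuous dual of $\Lambda$. By tensor-Hom adjunction, as in \cite[Lemma~7.1.2]{BD}, the completed stalk of the sheaf at $(\fm_\infty,\pi,1)$ is therefore $\cM^!_w$.

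Since $\rho$ is automorphic, the deformation rings away from $p$ are smooth at $\rho$ (see the proof of \cite[Thm.~7.2.20]{BD}). The following results of \cite{BD} apply, and none of them requires a condition on $P$.

\begin{itemize}
\item[(i)] The module $\cM^!_w$ is finite free over $S$ \cite[Prop.~3.3.2]{BD}. It is zero unless $w\geq w_\sF$ \cite[Thm.~3.3.9, Cor.~6.4.12]{BD}.
\item[(ii)] After adjoining formal variables to $A$ and extending scalars to $\C$, there is a surjection of $\Lambda$-algebras $A\to R$ with the following property. If $\cM^!_w\ne0$, the completed local ring of the eigenvariety is the quotient $R_w$ of $A$ \cite[Prop.~6.2.3, Thm.~6.4.1, Cor.~6.4.7, Cor.~7.1.9]{BD}.
\item[(iii)] The module $\cM(L_{w_0})$ is a module over the potentially crystalline quotient, which is $R/\fq_{w_0}$ \cite[Rem.~6.5.2, proof of Prop.~7.2.11]{BD}.
\end{itemize}

From now on we make the completed base change in (ii) on $A$, on $S$ and on all modules. It preserves minimal numbers of generators.

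\begin{lemma}\label{pair}
For $w\geq w_\sF$, the modules $\cM^!_w$ and $\cM^*_w$ are maximal Cohen--Macaulay over $R_w$ or zero, and $\cM^*_w\cong\Hom(\cM^!_w,\omega)$. The map $\cM^!_w\to\cM^*_w$ is injective, its cokernel is killed by a power of $b$, and
\[
(\cM^*_w/\cM^!_w)/I=\cM(Q_w/IQ_w)
\]
for every test ideal $I$. For other $w$ both modules vanish.
\end{lemma}
\begin{proof}
Let $\mathfrak a_e:=(I_e,s_1^e,\dots,s_q^e)\subset S$. Before the base change, Theorem \ref{dual}, (\ref{vermadual}) and (i) give isomorphisms of $A$-modules
\[
\cM^*_w/\mathfrak a_e\cong\Hom_E(\cM^!_w/\mathfrak a_e,E)\cong\Hom_S(\cM^!_w,S)/\mathfrak a_e.
\]
By Lemma \ref{ML}, $\cM^*_w\cong\Hom_S(\cM^!_w,S)$. If $\cM^!_w\ne0$, then $R_w$ acts faithfully on it and is a finite extension of $S$. So $\Hom_S(\cM^!_w,S)=\Hom_{R_w}(\cM^!_w,\omega)$.

For large $h$, multiplication by $b^h$ gives a map $\widetilde\nabla_w\to\widetilde\Delta_w$. So there is a map $\cM^*_w\to\cM^!_w$ whose composites with the natural map are both $b^h$. As the modules are free over $S$, the natural map is injective, with cokernel killed by $b^h$. The displayed formula follows from right exactness.
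\end{proof}

\begin{proposition}\label{cycles}
Let $\cM'$ be a direct summand of the functor $\cM$, and let $r$ be the rank of $\cM'(L_{w_0})$ over $R/\fq_{w_0}$. Then the corresponding summand $\cM'^{\,!}_w$ has rank $r$ over $R_w$ for every $w\geq w_\sF$. Moreover
\[
\len\cM'(M)_{\fq_v}=r\Ch_v(M)\qquad\text{for all }M\in\sC,\ v\geq w_\sF.
\]
\end{proposition}
\begin{proof}
Let $r_w$ be the rank of $\cM'^{\,!}_w$, with $r_w:=0$ unless $w\geq w_\sF$. Put $\ell_v(M):=\len\cM'(M)_{\fq_v}$. If $Z_v\subset Y_w$, the $a_i$ are a system of parameters of the domain $(R_w)_{\fq_v}$. The colength of this system on a maximal Cohen--Macaulay module is the rank of the module times the Hilbert--Samuel multiplicity of the system. We apply this to $\cM'^{\,!}_w$ and to $\cN^!_w$, and use Proposition \ref{N}(1). This gives
\begin{equation}\label{HS}
\ell_v(\Delta_w)=r_w\Ch_v(\Delta_w).
\end{equation}
If $Z_v\not\subset Y_w$, in particular unless $w\geq v$, both sides vanish. Also $\Ch_v(\Delta_v)=1$.

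In the Grothendieck group write $[L_w]=\sum_{u\leq w}c_{w,u}[\Delta_u]$. The coefficient $c_{w,u}$ is, up to sign, the Euler characteristic of the stalk of $\IC_w$ along $O_u$. Schubert varieties are smooth in codimension two. So for $v<w$ with $\lg(w)-\lg(v)\leq2$ we have $c_{w,v}=(-1)^{\lg(w)-\lg(v)}$ and $\Ch_v(L_w)=0$.

We prove $r_v=r$ by descending induction on $v\geq w_\sF$. First, $r=\ell_{w_0}(L_{w_0})=r_{w_0}$. Suppose that $v<w_0$ and that $r_u=r$ for all $u>v$. By (\ref{HS}), the additive function $\ell_v-r\Ch_v$ vanishes on $\Delta_u$ for $u\neq v$, and equals $r_v-r$ on $\Delta_v$. Hence
\[
0\leq\ell_v(L_w)=(-1)^{\lg(w)-\lg(v)}(r_v-r)\qquad\text{if }v<w,\ \lg(w)-\lg(v)\leq2.
\]
If $\lg(v)\leq\lg(w_0)-2$, both signs occur because $\sW^P$ is graded, and so $r_v=r$. Otherwise take $w=w_0$; by (iii) we have $\ell_v(L_{w_0})=0$, and again $r_v=r$. The last assertion follows from (\ref{HS}) by additivity.
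\end{proof}

\subsection{Companion constituents}

For $M\in\{\Delta_w,\nabla_w,L_w\}$ let
\[
\mathcal I(M):=\mathcal F_{P^-}^{G_p}(M^*,\pi\otimes\delta_P^{-1})
\]
be the Orlik--Strauch representation. Thus $\mathcal I(L_w)=C(ww_0,\sF)$. By the adjunction formula \cite[Lemma~7.1.1, proof of Lemma~7.1.6]{BD}, the space $\Hom_{G_p}(\mathcal I(M),\hS^{\an}[\fm_\rho])$ is dual to the quotient of $\cM(M)$ by the maximal ideal $\fm_A$ of $A$ and the maximal ideal of $\pi$ in the Bernstein centre. By (ii), the Bernstein centre acts on $\cM^!_w$ through $A$. The same then holds on $\cM^*_w\subset\cM^!_w[1/b]$, and on the quotients $\cM(M)$ of these two modules. Therefore, $\cH$-equivariantly and up to extension of scalars,
\begin{equation}\label{fibre}
\Hom_{G_p}\big(\mathcal I(M),\hS^{\an}[\fm_\rho]\big)\ \text{ is dual to }\ \cM(M)/\fm_A\cM(M).
\end{equation}

Let $W:=\cM(L_{w_0})/\fm_A$, which has dimension $m$. Since $\rho$ is irreducible, the corresponding automorphic representation of $\GL_n(\mathbb A_F)$ is cuspidal. Under Hypothesis \ref{TW}, it is the base change of a unique automorphic representation of $G$ which is $U_v$-spherical at the inert places, and this representation has multiplicity one \cite[Thms.~5.4, 5.9]{Lab}. So $W$ is dual to the tensor product of the $U_v$-invariants of its components at the bad $v\nmid p$. In particular $W$ is a simple $\cH_\C$-module.

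\begin{theorem}\label{sheaves}
For $w\geq w_\sF$ there is an isomorphism of pairs of $R_w$-modules
\[
(\cM^!_w\subset\cM^*_w)\cong(\cN^!_w\subset\cN^*_w)^{\oplus m}.
\]
Moreover, $W$ is the only simple module over the $A$-algebra $\mathfrak E\subset\End(\cM^*_w)$ generated by $\cH$.
\end{theorem}
\begin{proof}
Let $r$ be the rank given by Proposition \ref{cycles} for $\cM$ itself. Since $\cM(L_{w_0})$ is generated by $m$ elements, we have $r\leq m$. Since $\cM^!_{w_0}$ is non-zero and maximal Cohen--Macaulay, we have $r\geq1$.

Let $h\in\cH_\C$ act invertibly on $W$. Its generalized kernels on the finite length quotients of the modules $\cM(M)$ define a direct summand $\cM'$ of $\cM$. By Nakayama's lemma $\cM'(L_{w_0})=0$. By Proposition \ref{cycles}, $\cM'^{\,!}_w$ has rank zero, so it vanishes. Then so does the corresponding summand of $\cM^*_w$, which is $b$-torsion free. Thus $h$ is invertible on $\cM^*_w$, and hence in the finite $A$-algebra $\mathfrak E$.

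A simple $\mathfrak E$-module $W'$ is a finite dimensional simple $\cH_\C$-module. If $W'\not\cong W$, the density theorem gives an $h$ acting as $1$ on $W$ and as $0$ on $W'$, which is impossible. So the semisimple quotient of $\mathfrak E$ is $\End_\C(W)$. As $A$ is complete, matrix units lift to $\mathfrak E$. They preserve $\cM^!_w$. We obtain
\[
(\cM^!_w\subset\cM^*_w)\cong(\cA^!\subset\cA^*)^{\oplus m}
\]
for some pair of $R_w$-modules. In particular $m$ divides $r$. So $r=m$, and $\cA^!$, $\cA^*$ have rank one.

By Lemma \ref{pair} and the Krull--Schmidt theorem, $\cA^!\subset\cA^*$ is a dual pair. By Lemma \ref{pair} and Proposition \ref{cycles}, the length of $(\cA^*/\cA^!)/I$ at $\fq_v$ is $\Ch_v(Q_w/IQ_w)$. Theorem \ref{rigid} and Proposition \ref{N}(2) now show that this pair is isomorphic to $\cN^!_w\subset\cN^*_w$.
\end{proof}

\begin{theorem}\label{main}
Assume the hypotheses of Theorem \ref{intromain}, with $U^p$ any tame level allowed there. For $w\in\sW^P$, the dimension of $\Hom_{G_p}(\mathcal I(M),\hS^{\an}[\fm_\rho])$ is
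\[
m\,\mu_y(\IC_w),\qquad m\,\mu_y(j_{w!}\co),\qquad m\,\mu_y(j_{w*}\co)
\]
for $M=L_w$, $\Delta_w$, $\nabla_w$ respectively. In particular Theorem \ref{intromain} holds.
\end{theorem}
\begin{proof}
First take the level of \S\ref{patch}. Unless $w\geq w_\sF$, all the numbers are zero. Let $w\geq w_\sF$. By Theorem \ref{sheaves} and Proposition \ref{N}(1), the map $\cM(\Delta_w)\to\cM(\nabla_w)$ is the sum of $m$ copies of a flat pullback of $\gr j_{w!}\co\to\gr j_{w*}\co$. Both $\cM$ and $\gr$ are exact, so the images of these two maps are $\cM(L_w)$ and $\gr\IC_w$. The formulas now follow from (\ref{fibre}).

The spaces for the original level are cut out from these by an idempotent of $\cH$. By Theorem \ref{sheaves}, every $\cH$-constituent of $\cM(M)/\fm_A$ is isomorphic to $W$. Applying the idempotent therefore multiplies all the dimensions, including $m$, by the same ratio.

Finally, the adjunction formula \cite[Thm.~4.3]{Br} identifies the space attached to $\Delta_w$ with the second space in Theorem \ref{intromain}.
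\end{proof}

\begin{corollary}\label{cor}
We have $\mu_y(\IC_w)\neq0$ if and only if $w\geq w_\sF$. In that case $\mu_y(\IC_w)=1$ if $\cS_w$ is smooth at $y$, and in general $\mu_y(\IC_w)\geq\dim_\C(\omega_{\cS_w}\otimes\C(y))$. In particular Corollary \ref{introcor} holds.
\end{corollary}
\begin{proof}
The support of $\gr\IC_w$ is closed and conical, and it projects onto $\cS_w$. Above the smooth locus of $\cS_w$, this sheaf is a line bundle on the conormal bundle. This gives the first two assertions. Up to a line bundle, the lowest non-zero step of the Hodge filtration is the direct image of the canonical sheaf of a resolution of $\cS_w$ \cite{Sa3}. This direct image is $\omega_{\cS_w}$, as the singularities are rational. Its fibre at $y$ is the lowest graded piece of $\gr\IC_w\otimes\C(y,0)$.
\end{proof}

\begin{example}\label{ex}
Suppose that at one embedding $\tau$ the refinement has two blocks, of sizes $n_1$ and $n_2$, and that its first step is a member of the Hodge flag. At all other embeddings take $w$ to be the longest element.

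(1) Let $2\leq n_1<n_2$. At $\tau$, let $\cS_w$ consist of the flags whose $n_1$-dimensional member meets the first step of the refinement in dimension at least $n_1-1$. Up to a smooth factor, its germ at $y$ is the cone of $n_1\times n_2$ matrices of rank at most one. This cone has Cohen--Macaulay type $\binom{n_2-1}{n_1-1}$. So $C(ww_0,\sF)$ occurs in the socle at least $\binom{n_2-1}{n_1-1}m$ times, for instance at least $2m$ times for blocks $(2,3)$.

(2) Let $n_1=n_2=2$ and $w=w_0$. Up to a smooth factor, $j_{w*}\co$ is the module $\co[\det^{-1}]$ on $2\times2$ matrices. The lowest step of its Hodge filtration lies in $\co\cdot\det^{-1}$, which does not generate this $D$-module at the origin \cite[Thm.~1.1]{Ra}. Hence $\mu_y(j_{w*}\co)\geq2$, and $\cM^*_{w_0}$ is not free over $R_{w_0}$. This is in contrast with the trianguline case treated in \cite{HHS}.
\end{example}

\begin{remark}
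Theorem \ref{sheaves} determines the patching functor on the modules $L_w$, $\Delta_w$, $\nabla_w$, and on the deformations $\widetilde\Delta_w$, $\widetilde\nabla_w$. We do not determine it on the whole of $\sC$, which would require comparing the isomorphisms for different $w$. We also do not address the existence of automorphic $\rho$ with a prescribed $w_\sF$.
\end{remark}

\end{document}
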